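\documentclass[12pt,tbtags,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HM}{\mathcal{M}}
\newcommand{\HN}{\mathcal{N}}
\newcommand{\HK}{\mathcal{K}}
\newcommand{\HF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Invariant subspaces of $\ell^p_A$]{Invariant subspaces of $\ell^p_A$ and factorization in Fig\`a-Talamanca--Herz algebras}
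\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell^p_A$ be the space of analytic functions on the unit disc with $p$-summable Taylor coefficients. The index of a shift invariant subspace $\HM\ne(0)$ is the dimension of $\HM/z\HM$. It always equals 1 if $p=1$ or $p=2$, while Abakumov and Borichev proved that every index occurs if $2<p<\infty$. We settle the remaining case: if $1<p<2$, then every index $1,2,\dots,\infty$ occurs, even though $\ell^p_A\subseteq H^2$. In fact, each operator on $\ell^p$ of spectral radius less than 1 is similar to the shift on a quotient of two invariant subspaces.

These results follow from a factorization theorem for the Fig\`a-Talamanca--Herz algebras $A_p(G)$. For a locally compact abelian group $G$ and conjugate exponents $1<p,q<\infty$, $p\ne2$, we show that
$$A_p(G)=\{f*g: f\in L^p(G),\ g\in L^q(G)\}$$
if and only if $G$ is noncompact or finite. Furthermore, for $1<p<2$ we find functions in $\ell^p_A$ that are not quotients of multipliers, and we show that the obstruction to $\ell^p$-dimension which Monod and Petersen discovered for $p>2$ is present in this range as well.
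\end{abstract}

\maketitle

\section{Introduction}

A basic invariant of a shift invariant subspace $\HM\ne(0)$ of a space of analytic functions on the unit disc $\D$ is its index, $\dim \HM/z\HM$. By Beurling's theorem \cite{Beurling} the index is always 1 in the Hardy space $H^2$. Richter and Shields \cite{RiSh} proved the same for the Dirichlet space, and Richter \cite{Richter} for a class of Banach algebras that includes the analytic Wiener algebra. The Bergman space is different. Apostol, Bercovici, Foias, and Pearcy \cite{ABFP} discovered that it has invariant subspaces of every index, and concrete constructions in this and other large spaces were given by Hedenmalm \cite{Hedenmalm}, Hedenmalm-Richter-Seip \cite{HRS}, and Borichev \cite{Borichev}. For a wide class of Hilbert spaces Aleman-Richter-Sundberg \cite{ARS} showed that what separates the two kinds of behaviour is the existence of nontangential limits.

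Outside Hilbert space the picture has been incomplete even for the unweighted shift, that is, for multiplication by $z$ on
$$\ell^p_A=\Big\{f=\sum_{n=0}^\infty \hat f(n)z^n:\ \sum_{n=0}^\infty|\hat f(n)|^p<\infty\Big\}.$$
The cases $p=1$ and $p=2$ are covered by the results above. In 2002 Abakumov and Borichev \cite{AB} constructed invariant subspaces of every index for $2<p<\infty$. To our knowledge it has remained open whether an index other than 1 is possible for any $p$ with $1<p<2$. Here $\ell^p_A$ lies between two spaces in which the index is always 1, and all of its functions have nontangential limits almost everywhere. The book \cite{CMR} contains an account of the function theory of these spaces.

In this paper we show that every index occurs for every $1<p<2$. We obtain the subspaces by solving systems of convolution equations, and the natural setting for such systems is the algebra $A_p(G)$ of Fig\`a-Talamanca \cite{FT} and Herz \cite{Herz}. Its elements are infinite sums of convolutions of an $L^p$-function with a function in the dual space. Eymard \cite{Eymard64} proved that for $p=2$ one term is always enough. Whether this is so for $p\ne2$ is a question from the early days of the theory, for which we refer to the survey \cite{Eymard71}. We answer it for all locally compact abelian groups and for many nonabelian ones.

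One step of our proof resembles an idea from the work of Aleman, Perfekt, Richter, Sundberg, and Sunkes \cite[Section~4]{APRSS} on the Drury-Arveson space. They substitute a sum of independent monomials into functions of one variable. The multinomial coefficients then turn the ambient norm into a differently weighted norm, and obstructions that are evident in the weighted space are inherited by the ambient one. Substitutions of single monomials have recently been used to study cyclicity in weighted $\ell^p$-spaces, see \cite{AN}. We will see that as the number of monomials tends to infinity, the space that emerges inside $\ell^p$ is a Fock-type space of entire functions, which has no nonconstant multipliers. This supplies the estimate that is needed to run the approximation scheme of S.~Brown \cite{Brown}, in the form for systems that was developed in \cite{ABFP,BFP}. The scheme itself is well-known, also in Banach spaces \cite{Eschmeier}. Convolution equations were already used for the index problem in \cite{AB}, and polynomials with independent frequencies are a familiar tool in $\ell^p$, see e.g.\ \cite{LO}.

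Section~\ref{sec:prelim} contains the definitions and two elementary lemmas, and the results are stated in Section~\ref{sec:main}. The embedding of the Fock-type spaces is the subject of Section~\ref{sec:embed}. We prove the theorems about general groups in Section~\ref{sec:groups}, and we specialize to the shift in Section~\ref{sec:shift}. Section~\ref{sec:questions} lists some problems that we have not been able to resolve.

\section{Preliminaries}\label{sec:prelim}

Unless otherwise stated, $1<p<\infty$ and $1/p+1/q=1$. All subspaces are closed.

Let $G$ be a locally compact group with a left Haar measure. For $f\in L^p(G)$ and $g\in L^q(G)$ we write $\check g(\xi)=g(\xi^{-1})$ and
$$(f\star g)(\xi)=(f*\check g)(\xi)=\int_G f(\xi\eta)g(\eta)\,d\eta .$$
The space $A_p(G)$ consists of the functions $u=\sum_{r=1}^\infty f_r\star g_r$ with $\sum_r\|f_r\|_p\|g_r\|_q<\infty$, and $\|u\|_{A_p}$ is the infimum of these sums. It is a Banach space of continuous functions, and
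$$\sup_G|u|\le\|u\|_{A_p},\qquad \|f\star g\|_{A_p}\le\|f\|_p\|g\|_q .$$
Since $(f\star g)(\xi)=(g\star f)(\xi^{-1})$, the map $u\to\check u$ is an isometry of $A_p(G)$ onto $A_q(G)$ that interchanges the factors. Thus, in questions of factorization with $p\neq 2$ one may assume that $p<2$.

If $\Delta$ is the modular function and $\lambda\in G$, then
$$R_\lambda f(\eta)=\Delta(\lambda)^{-1/p}f(\eta\lambda^{-1})$$
defines an isometry of $L^p(G)$. We use the same symbol for the corresponding isometry of $L^q(G)$. A change of variables gives
\begin{equation}\label{invariance}
(R_\lambda f)\star(R_\lambda g)=f\star g .
\end{equation}

When $G=\Z$ we regard sequences as formal Laurent series $f=\sum_n\hat f(n)z^n$. In particular, the constant 1 is the unit mass at the origin, and $\|f\|_p$ is the $\ell^p$-norm of the coefficients. If $p\le2$, then $\ell^p(\Z)$ is contractively contained in $L^2(\T)$, $\T=\partial\D$. We write $\|f\|_\T$ for the supremum norm on $\T$, and $A(\D)$ for the disc algebra. With the pairing $\la f,g\ra=\sum_n\hat f(n)\hat g(n)$ we have
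\begin{equation}\label{coeff}
f\star g=\sum_{n\in\Z}\la z^{-n}f,g\ra z^n\quad\text{and}\quad (Pf)\star g=P\cdot(f\star g)
\end{equation}
for every Laurent polynomial $P$.

A subspace $\HM\subseteq\ell^p_A$ is invariant if $z\HM\subseteq\HM$. The shift is an isometry, so $z\HM$ is closed. We let $[f_1,f_2,\dots]$ denote the closed span of the functions $z^nf_i$ with $n\ge0$, and $[f_1,f_2,\dots]_\Z$ the closed span of the $z^nf_i$ with $n\in\Z$.

\begin{lemma}\label{LemIndex}
Let $N\in\N\cup\{\infty\}$. Suppose that $N$ functions $f_i\in\ell^p_A$ and $N$ sequences $g_j\in\ell^q(\Z)$ satisfy
\begin{equation}\label{biorth}
f_i\star g_j=\delta_{ij}\quad\text{for all } i,j.
\end{equation}
Then the invariant subspace $\HM$ generated by the $f_i$ has index $N$.
\end{lemma}

\begin{proof}
By \eqref{coeff} we have $\la z^nf_i,g_j\ra=\delta_{ij}\delta_{n0}$. Hence each $g_j$ annihilates $z\HM$, and the $f_i$ are linearly independent modulo $z\HM$. If $N$ is finite, then $z\HM+\operatorname{span}\{f_i\}$ is closed and contains all $z^nf_i$, $n\ge0$, so it equals $\HM$.
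\end{proof}

\begin{example}\label{ExHilbert}
If $p=2$ and $N\ge2$, then \eqref{biorth} has no solution.
\end{example}

Indeed, in this case $f_i\star g_j$ is the integrable function $f_i(z)g_j(\overline z)$, and the matrix with these entries has rank at most 1 at almost every point of $\T$.

Now let $1<p<2$. We call $\varphi\in\ell^p(\Z)$ a multiplier if $f\to\varphi f$ is a bounded operator on $\ell^p(\Z)$. Every element of $\ell^1(\Z)$ is a multiplier, and by translation invariance so is every multiplier of $\ell^p_A$. The Fej\'er means of a multiplier $\varphi$ are averages of its rotations, so they are bounded in multiplier norm. They converge to $\varphi$ in $\ell^p(\Z)$, and hence in the strong operator topology. It follows that
\begin{equation}\label{multInv}
\varphi f\in[f]_\Z\quad\text{for all } f\in\ell^p(\Z).
\end{equation}
For $g\in\ell^q(\Z)$ we define the translation invariant subspace
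$$\HK_g=\{h\in\ell^p(\Z):h\star g=0\}.$$

\begin{lemma}\label{LemKernel}
Let $1<p<2$, $f\in\ell^p(\Z)$, and $g\in\ell^q(\Z)$. Assume that $|f|\ge1/2$ a.e.\ on $\T$ and that $f\star g$ is a constant $c\ne0$. Then

(a) $\HK_g\cap[f]_\Z=(0)$, and

(b) $\HK_g$ contains no nonzero multiplier.
\end{lemma}

\begin{proof}
(a) If $h=Pf$ for a Laurent polynomial $P$, then $h\star g=cP$ is the Fourier series of $ch/f$. Each coefficient of $h\star g$ and each Fourier coefficient of $h/f\in L^2(\T)$ depends continuously on $h\in\ell^p(\Z)$. Thus $h\star g$ is the Fourier series of $ch/f$ for all $h\in[f]_\Z$, and (a) follows.

(b) Let $\varphi\in\HK_g$ be a multiplier. Then $\varphi P\in\HK_g$ for all Laurent polynomials $P$, and letting $P\to f$ we obtain $\varphi f\in\HK_g$. By \eqref{multInv} and (a) we have $\varphi f=0$, hence $\varphi=0$.
\end{proof}

\section{Statements of the main results}\label{sec:main}

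We begin with the solution of the index problem.

\begin{theorem}\label{ThmIndex}
Let $1<p<2$. There are $f_1,f_2,\ldots\in\ell^p_A\cap A(\D)$ such that $[f_1,\dots,f_N]$ has index $N$ for every $N\in\N$, and $[f_1,f_2,\dots]$ has infinite index.
\end{theorem}

Together with the results of \cite{Beurling,Richter,AB} that were quoted in the Introduction, this gives the complete answer.

\begin{corollary}
Let $1\le p<\infty$. If $p\in\{1,2\}$, then every nonzero invariant subspace of $\ell^p_A$ has index 1. For all other $p$ every index in $\N\cup\{\infty\}$ occurs.
\end{corollary}

The subspace of infinite index has a universal property of the kind that is known for the Bergman shift from \cite{ABFP,BFP}.

\begin{theorem}\label{ThmUniversal}
Let $1<p<2$. There is an invariant subspace $\HM\subseteq\ell^p_A$ with the following property. For every bounded operator $T$ on $\ell^p(\N)$ with spectral radius less than 1 there is an invariant subspace $\HN\subseteq\HM$ such that the operator induced by the shift on $\HM/\HN$ is similar to $T$.
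\end{theorem}

Consequently, the invariant subspace lattice of any bounded operator on $\ell^p(\N)$ is isomorphic to an interval in the lattice of the shift.

Both theorems rest on the following factorization result. Its hypothesis holds for all noncompact locally compact abelian groups, all noncompact connected Lie groups, and all discrete groups with an infinite abelian subgroup.

\begin{theorem}\label{ThmSystem}
Let $p\ne2$, and let $G$ be a locally compact group that has a closed noncompact abelian subgroup. Let $N\in\N$, $\delta>0$, and suppose that $f_i^0\in L^p(G)$, $g_j^0\in L^q(G)$, and $u_{ij}\in A_p(G)$ satisfy
$$\|u_{ij}-f_i^0\star g_j^0\|_{A_p}<\delta^2,\qquad 1\le i,j\le N.$$
Then there are $f_i\in L^p(G)$ and $g_j\in L^q(G)$ such that for all $i,j$
$$f_i\star g_j=u_{ij},\qquad\|f_i-f_i^0\|_p<N\delta,\qquad\|g_j-g_j^0\|_q<N\delta .$$
Furthermore, if $G=\Z$ and $p<2$, then one can arrange that $f_i-f_i^0\in A(\D)$ and $\|f_i-f_i^0\|_\T<N\delta$.
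\end{theorem}

Example~\ref{ExHilbert} shows that $p=2$ must be excluded.

\begin{corollary}\label{CorFactor}
Let $p$ and $G$ be as in Theorem~\ref{ThmSystem}.

(a) If $u\in A_p(G)$ and $\eps>0$, then $u=f\star g$ for some $f\in L^p(G)$ and $g\in L^q(G)$ with $\|f\|_p\|g\|_q<\|u\|_{A_p}+\eps$.

(b) For every infinite matrix $(u_{ij})_{i,j\in\N}$ with entries in $A_p(G)$ there are $f_i\in L^p(G)$ and $g_j\in L^q(G)$ with $f_i\star g_j=u_{ij}$ for all $i,j$.
\end{corollary}

Some hypothesis on $G$ is needed even for part (a). For abelian groups we can say exactly when it holds.

\begin{theorem}\label{ThmAbelian}
Let $p\ne2$, and let $G$ be a locally compact abelian group. Then every $u\in A_p(G)$ is of the form $f*g$ with $f\in L^p(G)$ and $g\in L^q(G)$, if and only if $G$ is noncompact or finite.
\end{theorem}

Thus, one convolution is enough on $\Z^d$ and $\R^d$, but not on $\T$.

We return to sequences. Every function in a complete Pick space is a quotient of two multipliers \cite{AHMR}, and in \cite[Section~6]{APRSS} this fact is used to reduce questions about invariant subspaces to questions about multipliers. Our last theorem shows that no such reduction is possible in $\ell^p_A$.

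\begin{theorem}\label{ThmNoMult}
Let $1<p<2$. There are nonzero functions $h_1,h_2,\ldots\in\ell^p_A\cap A(\D)$ with $\|h_i-1\|_p\to0$ such that for each $m\ge2$ the subspace $[h_2,\dots,h_m]_\Z$ contains no nonzero multiplier, and
$$[h_2,\dots,h_m]_\Z\cap[h_1]_\Z=(0).$$
\end{theorem}

\begin{corollary}\label{CorExhaust}
Let $1<p<2$.

(a) There is a function in $\ell^p_A\cap A(\D)$ that is not a quotient of two multipliers.

(b) If $\Gamma$ is a discrete group with an element of infinite order, then $\ell^p(\Gamma)$ has left invariant subspaces $F\ne(0)$ and $E_1\subseteq E_2\subseteq\dots$ such that $\bigcup_mE_m$ is dense, but $E_m\cap F=(0)$ for all $m$.
\end{corollary}

For $p=2$ the situation in (b) is ruled out by von Neumann dimension, and Gaboriau asked what happens for other $p$. Monod and Petersen \cite{MP} constructed such subspaces for $2<p<\infty$ and every group with an infinite elementary amenable subgroup. Part (b) provides examples in the complementary range of exponents.

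\section{An embedding of Fock-type spaces}\label{sec:embed}

In this section $1<p<2$. According to \cite[Lemma~4.5]{APRSS}, the substitution $\zeta=z_1^2+\dots+z_n^2$ carries a weighted Dirichlet space of the disc isomorphically into the Drury-Arveson space, with a weight that depends on $n$. We make an analogous substitution in $\ell^p(\Z^n)$ and in its dual, and we let $n\to\infty$.

For $1<r<\infty$ let $\HF_r$ be the space of entire functions $P=\sum_k\hat P(k)\zeta^k$ with
$$\|P\|_{\HF_r}^r=\sum_{k=0}^\infty(k!)^{r-1}|\hat P(k)|^r<\infty .$$
Then $\HF_2$ is the classical Fock space, and
\begin{equation}\label{monomials}
\|\zeta^k\|_{\HF_p}=(k!)^{1/q},\qquad\|\zeta^k\|_{\HF_q}=(k!)^{1/p}.
\end{equation}

If $c$ is a Laurent polynomial in $z_1,\dots,z_n$, then $\|c\|_r$ denotes the $\ell^r$-norm of its coefficients, and $\check c=c(1/z_1,\dots,1/z_n)$. For $A\subseteq\{1,\dots,n\}$ put $z_A=\prod_{\nu\in A}z_\nu$, and let $\sigma_k=\sum_{|A|=k}z_A$. For polynomials $P$ and $Q$ in one variable define
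$$J_nP=\sum_k\hat P(k)\,k!\,n^{-k/p}\sigma_k,\qquad J_n'Q=\sum_k\hat Q(k)\,k!\,n^{-k/q}\check\sigma_k .$$
By the multinomial theorem $J_nP$ is the square-free part of
$$P\big(n^{-1/p}(z_1+\dots+z_n)\big).$$
We have discarded the other terms in order to be able to treat groups with torsion. The second part of the next lemma says that in the limit multiplication by $J_n\zeta$ acts on the copy of $\HF_q$ as the derivative $\partial=d/d\zeta$.

\begin{lemma}\label{LemEmbed}
Let $P$ and $Q$ be polynomials.

(a) We have $\|J_nP\|_p\le\|P\|_{\HF_p}$ and $\|J'_nQ\|_q\le\|Q\|_{\HF_q}$, with equality in the limit as $n\to\infty$.

(b) We have $\|(J_nP)(J_n'Q)-J_n'(P(\partial)Q)\|_q\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
(a) This holds because $\|J_nP\|_p^p=\sum_k|\hat P(k)|^p(k!)^pn^{-k}\binom nk$, and $n^{-k}\binom nk$ tends to $1/k!$ from below. The same calculation applies to $J_n'$.

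(b) By linearity we may take $P=\zeta^j$ and $Q=\zeta^k$. Let $n\ge j+k$. We sort the terms of $\sigma_j\check\sigma_k$ according to the number $l$ of variables that cancel, and obtain
$$\sigma_j\check\sigma_k=\sum_{l=0}^{\min(j,k)}\binom{n-j-k+2l}{l}\tau_l,\qquad
\tau_l=\sum_{\substack{|A|=j-l,\ |B|=k-l\\ A\cap B=\emptyset}}\frac{z_A}{z_B}.$$
The binomial coefficient is at most $n^l$, and $\tau_l$ is a sum of at most $n^{j+k-2l}$ distinct monomials. Put
$$\theta=\frac1p-\frac1q=1-\frac2q>0 .$$
Then the contribution of the $l$-th term to $(J_nP)(J'_nQ)$ has $\ell^q$-norm at most
$$j!\,k!\,n^{-j/p-k/q}\,n^l\,n^{(j+k-2l)/q}=j!\,k!\,n^{-(j-l)\theta}.$$
This tends to 0 unless $l=j$. If $j>k$, then there is no term with $l=j$, and also $P(\partial)Q=0$. If $j\le k$, then $\tau_j=\check\sigma_{k-j}$, and the remaining contribution is
$$j!\,k!\,n^{-j/p-k/q}\binom{n-k+j}{j}\check\sigma_{k-j}
=\frac{j!}{n^j}\binom{n-k+j}{j}\,J_n'(\partial^j\zeta^k).$$
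The numerical factor on the right tends to 1, and $\|J_n'(\partial^j\zeta^k)\|_q$ is bounded by (a).
\end{proof}

We will apply the lemma to the polynomials
$$s_n=J_n\zeta=n^{-1/p}\sum_{\nu=1}^nz_\nu,\qquad t_n=J_n'\zeta=n^{-1/q}\sum_{\nu=1}^nz_\nu^{-1}.$$

\begin{corollary}\label{CorBlocks}
We have $\|s_n\|_p=\|t_n\|_q=1$, $\|s_n\|_q\to0$, and $\|s_nt_n-1\|_q\to0$. Furthermore, if $k\in\N$ is fixed and
$$a_n=J_n\zeta^k,\qquad b_n=\frac{J_n'\zeta^{k+1}}{(k+1)!},\qquad r_n=t_n-a_nb_n,$$
then $\|a_n\|_p\|b_n\|_q\le(k+1)^{-1/q}$ and $\|r_n\|_q\to0$.
\end{corollary}

\begin{proof}
The norms of $s_n$ and $t_n$ are computed directly, and $\|s_n\|_q=n^{-\theta}$. The other two limits follow from Lemma~\ref{LemEmbed} (b), since $\partial\zeta=1$ and $\partial^k\zeta^{k+1}=(k+1)!\,\zeta$. Finally, part (a) of that lemma and \eqref{monomials} give
$$\|a_n\|_p\|b_n\|_q\le(k!)^{1/q}\,((k+1)!)^{1/p-1}=(k+1)^{-1/q}.\qedhere$$
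\end{proof}

Thus $t_n$ is small in $A_p(\Z^n)$, although it is a unit vector in $\ell^q$. This is the decisive point of the paper. The gain $(k+1)^{1/q}$ equals $\|\zeta^{k+1}\|_{\HF_p}/\|\zeta^k\|_{\HF_p}$, so it comes from the unboundedness of multiplication by $\zeta$ on $\HF_p$.

\section{Fig\`a-Talamanca--Herz algebras}\label{sec:groups}

By the symmetry noted in Section~\ref{sec:prelim} we may assume throughout this section that $1<p<2$.

\subsection{Lemmas about sums of translates}

Let $\Omega_{n,m}$ be the set of $\alpha\in\{-1,0,1\}^n$ such that $\supp\alpha=\{\nu:\alpha_\nu\ne0\}$ has at most $m$ elements. For elements $\lambda_1,\dots,\lambda_n$ of an abelian group we write $\lambda(\alpha)=\sum_\nu\alpha_\nu\lambda_\nu$.

\begin{lemma}\label{LemSeparated}
Let $H$ be a noncompact locally compact abelian group, let $K=-K$ be a compact subset with $0\in K$, and let $m,n\in\N$. There are $\lambda_1,\dots,\lambda_n\in H$ such that for all $\alpha,\beta\in\Omega_{n,m}$
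\begin{equation}\label{separated}
\lambda(\alpha)-\lambda(\beta)\in K\ \Longrightarrow\ \supp\alpha=\supp\beta .
\end{equation}
If $H=\Z$, then the $\lambda_\nu$ can be taken to be distinct positive integers that do not exceed $3|K|(2n)^{2m}$.
\end{lemma}

\begin{proof}
We choose the elements one after the other. Given $\lambda_1,\dots,\lambda_{\nu-1}$, consider the compact symmetric set
$$K_\nu=K+\Big\{\sum_{i<\nu}\mu_i\lambda_i:\ \mu_i\in\Z,\ \sum_{i<\nu}|\mu_i|\le2m\Big\}.$$

Suppose first that the subgroup $2H=\{2\lambda:\lambda\in H\}$ is not relatively compact. Choose $\lambda_\nu$ so that $2\lambda_\nu\notin K_\nu+K_\nu$. Then neither $\lambda_\nu$ nor $2\lambda_\nu$ is in $K_\nu$. If $\alpha\ne\beta$ and $\nu$ is the last index where they differ, then $\lambda(\alpha)-\lambda(\beta)\in K$ would imply $(\alpha_\nu-\beta_\nu)\lambda_\nu\in K_\nu$, which is impossible. Hence \eqref{separated} holds.

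If $H=\Z$, we instead let $\lambda_\nu$ be the least positive integer with $\lambda_\nu,2\lambda_\nu\notin K_\nu$, and the same argument applies. The bound follows from $|K_\nu|\le|K|(2n)^{2m}$, and the $\lambda_\nu$ are distinct because $\lambda_i\in K_\nu$ for $i<\nu$.

Finally, suppose that the closure $H_0$ of $2H$ is compact, and choose $\lambda_\nu\notin K_\nu+H_0$. If $\supp\alpha\ne\supp\beta$, then there is a last index $\nu$ with $\alpha_\nu-\beta_\nu=\pm1$. All later differences are even. Thus $\lambda(\alpha)-\lambda(\beta)\in K$ would imply $\lambda_\nu\in K_\nu+H_0$, and again \eqref{separated} holds.
\end{proof}

For $G=\Z$ we will use the following consequence of the Salem-Zygmund inequality, see \cite[Chapter~6]{Kahane}. There is an absolute constant $C_0$ such that for distinct positive integers $\lambda_1,\dots,\lambda_n\le M$, $M\ge2$, one can find signs $\epsilon_\nu=\pm1$ with
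\begin{equation}\label{SZ}
\Big\|\sum_{\nu=1}^n\epsilon_\nu z^{\lambda_\nu}\Big\|_\T\le C_0\sqrt{n\log M}.
\end{equation}

In the next two lemmas $G$ is a locally compact group with a closed noncompact abelian subgroup $H$.

\begin{lemma}\label{LemOneTerm}
Let $v\in L^p(G)$ and $w\in L^q(G)$ have compact support. Let $X\subseteq L^p(G)$ and $Y\subseteq L^q(G)$ be finite sets, let $S\subseteq G$ be compact, and let $\eps>0$. Then there are compactly supported functions $x$ and $y$ which vanish on $S$ and satisfy
\begin{enumerate}
\item $\|x\|_p=\|v\|_p$ and $\|y\|_q=\|w\|_q$,
\item $\|x\star y-v\star w\|_{A_p}<\eps$,
\item $\|f\star y\|_{A_p}<\eps$ for all $f\in X$, and $\|x\star g\|_{A_p}<\eps$ for all $g\in Y$.
\end{enumerate}
If $G=\Z$, then $x$ can be taken to be an analytic polynomial with $\|x\|_\T<\eps$.
\end{lemma}

\begin{proof}
The norms of $x$ and $y$ are prescribed, so by approximation we may assume that the functions in $X$ and $Y$ have compact support. We enlarge $S$ so that it contains the identity, these supports, and those of $v$ and $w$. If $G=\Z$, we take $H=\Z$ and $S=\{-L,\dots,L\}$ for some $L$. Put $K=H\cap S^{-1}S$.

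Let $k,n\in\N$, set $m=2k+1$, and choose $\lambda_1,\dots,\lambda_n\in H$ by Lemma~\ref{LemSeparated}. If $G=\Z$, then choose signs $\epsilon_\nu$ as in \eqref{SZ}, and otherwise let $\epsilon_\nu=1$. Define two commuting tuples of invertible isometries by
$$U_\nu=\epsilon_\nu R_{\lambda_\nu}\ \text{ on }L^p(G),\qquad V_\nu=\epsilon_\nu R_{\lambda_\nu}^{-1}\ \text{ on }L^q(G).$$
By \eqref{invariance}, for every Laurent polynomial $c$ in $n$ variables
\begin{equation}\label{move}
(c(U)f)\star g=f\star(c(V)g),\qquad f\in L^p(G),\ g\in L^q(G).
\end{equation}

Suppose that $f$ and $g$ are supported in $S$. Then $U^\alpha f$ is supported in $S\lambda(\alpha)$, and $V^\alpha g$ is supported in $S\lambda(-\alpha)$. If $\alpha,\beta\in\Omega_{n,m}$ and $S\lambda(\alpha)$ meets $S\lambda(\beta)$, then $\supp\alpha=\supp\beta$ by \eqref{separated}. Hence no point lies in more than $2^m$ of these sets, and
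\begin{equation}\label{overlap}
\|c(V)g\|_q\le2^m\|c\|_q\|g\|_q
\end{equation}
whenever all exponents of $c$ belong to $\Omega_{n,m}$. If in addition different exponents of $c$ have different supports, then the translates involved are disjoint, and
\begin{equation}\label{disjoint}
\|c(U)f\|_p=\|c\|_p\|f\|_p,\qquad\|c(V)g\|_q=\|c\|_q\|g\|_q .
\end{equation}
In the notation of Corollary~\ref{CorBlocks}, \eqref{disjoint} applies to $s_n,t_n,a_n$, and $b_n$, while \eqref{overlap} applies to $s_nt_n-1$ and $r_n$.

Now set
$$x=s_n(U)v,\qquad y=t_n(V)w.$$
Then (1) follows from \eqref{disjoint}. Both functions are supported in $\bigcup_\nu S\lambda_\nu$, which is disjoint from $S=S\lambda(0)$. By \eqref{move}, for $f\in X$ and $g\in Y$ we have
\begin{align*}
x\star y-v\star w&=v\star\big((s_nt_n-1)(V)w\big),\\
x\star g&=v\star(s_n(V)g),\\
f\star y&=(a_n(U)f)\star(b_n(V)w)+f\star(r_n(V)w).
\end{align*}
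Therefore
\begin{align*}
\|x\star y-v\star w\|_{A_p}&\le2^m\|s_nt_n-1\|_q\|v\|_p\|w\|_q,\\
\|x\star g\|_{A_p}&\le\|s_n\|_q\|v\|_p\|g\|_q,\\
\|f\star y\|_{A_p}&\le\big((k+1)^{-1/q}+2^m\|r_n\|_q\big)\|f\|_p\|w\|_q .
\end{align*}
First fix $k$ so that $(k+1)^{-1/q}\|f\|_p\|w\|_q<\eps/2$ for all $f\in X$. Then Corollary~\ref{CorBlocks} shows that (2) and (3) hold for all large $n$.

If $G=\Z$, then $x=n^{-1/p}v\sum_\nu\epsilon_\nu z^{\lambda_\nu}$. This is an analytic polynomial, because $\lambda_\nu>2L$. Since $K$ and $m$ are fixed, \eqref{SZ} gives $\|x\|_\T=O(n^{1/2-1/p}\sqrt{\log n})$, and this tends to 0.
\end{proof}

\begin{lemma}\label{LemApprox}
Let $\delta,\eps>0$, let $u\in A_p(G)$ with $\|u\|_{A_p}<\delta^2$, and let $X\subseteq L^p(G)$, $Y\subseteq L^q(G)$ be finite sets. Then there are $x\in L^p(G)$ and $y\in L^q(G)$ with
$$\|x\|_p<\delta,\qquad\|y\|_q<\delta,\qquad\|x\star y-u\|_{A_p}<\eps,$$
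and such that condition (3) of Lemma~\ref{LemOneTerm} holds. If $G=\Z$, then $x$ can be taken to be an analytic polynomial with $\|x\|_\T<\eps$.
\end{lemma}

\begin{proof}
By scaling we may assume $\delta=1$. Choose nonzero compactly supported $v_r,w_r$, $1\le r\le R$, such that
$$\Big\|u-\sum_{r=1}^Rv_r\star w_r\Big\|_{A_p}<\frac\eps2\quad\text{and}\quad\sum_{r=1}^Rc_r<1,\quad\text{where } c_r=\|v_r\|_p\|w_r\|_q .$$
After multiplying $v_r$ and dividing $w_r$ by the same positive number we have $\|v_r\|_p^p=\|w_r\|_q^q=c_r$.

Apply Lemma~\ref{LemOneTerm} to the pairs $(v_r,w_r)$ in turn, with $\eps'=\eps/(2R^2)$, to obtain pairs $(x_r,y_r)$. At each step we adjoin the previously constructed $x_r$ to $X$ and the previously constructed $y_r$ to $Y$, and we let $S$ be the union of their supports. Then the $x_r$ have disjoint supports, as do the $y_r$, and $\|x_r\star y_{r'}\|_{A_p}<\eps'$ whenever $r\ne r'$.

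Let $x=\sum_rx_r$ and $y=\sum_ry_r$. Then $\|x\|_p^p=\|y\|_q^q=\sum_rc_r<1$ and
$$\Big\|x\star y-\sum_rv_r\star w_r\Big\|_{A_p}<R^2\eps'=\frac\eps2.$$
Each of the other quantities in the statement is less than $R\eps'<\eps$.
\end{proof}

\subsection{The proof of Theorem \ref{ThmSystem}}

With Lemma~\ref{LemApprox} available we can follow the iteration from \cite{ABFP,BFP}.

\begin{proof}[Proof of Theorem \ref{ThmSystem}]
Choose $0<\delta_0<\delta$ so that the hypothesis still holds with $\delta_0$, and then choose $\delta_m>0$, $m\ge1$, with $\sum_{m\ge0}\delta_m<\delta$. Suppose that for some $m\ge0$ we have found $f_i^m$ and $g_j^m$ such that the errors $d_{ij}=u_{ij}-f_i^m\star g_j^m$ satisfy $\|d_{ij}\|_{A_p}<\delta_m^2$.

Let $0<\eps<\delta_m$ with $(N^2+2N)\eps<\delta_{m+1}^2$. We apply Lemma~\ref{LemApprox} to the $N^2$ errors in turn and obtain pairs $(x_{ij},y_{ij})$. At each step $X$ consists of the $f_i^m$ and the $x$'s found so far, and $Y$ consists of the $g_j^m$ and the $y$'s found so far. Set
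$$f_i^{m+1}=f_i^m+\sum_{l=1}^Nx_{il},\qquad g_j^{m+1}=g_j^m+\sum_{k=1}^Ny_{kj}.$$
Then
\begin{align*}
f_i^{m+1}\star g_j^{m+1}-u_{ij}=(x_{ij}\star y_{ij}-d_{ij})&+\sum_{(k,l)\ne(i,j)}x_{il}\star y_{kj}\\
&+\sum_kf_i^m\star y_{kj}+\sum_lx_{il}\star g_j^m .
\end{align*}
In the first sum $x_{il}$ and $y_{kj}$ come from different steps. Hence each of the $N^2+2N$ terms on the right has norm less than $\eps$, and the new errors have norm less than $\delta_{m+1}^2$.

We have $\|f_i^{m+1}-f_i^m\|_p<N\delta_m$ and $\|g_j^{m+1}-g_j^m\|_q<N\delta_m$. Thus the sequences converge to limits $f_i$ and $g_j$ that satisfy the required estimates, and $f_i\star g_j=u_{ij}$ because $\delta_m\to0$. If $G=\Z$, then $f_i^{m+1}-f_i^m$ is an analytic polynomial with supremum norm less than $N\delta_m$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFactor}]
For (a) take $N=1$, $f_1^0=g_1^0=0$, and $\delta^2=\|u\|_{A_p}+\eps$.

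For (b) choose $0<c_m\le1$ so that $c_m\|u_{ij}\|_{A_p}<(2^{-m}/m)^2$ whenever $\max(i,j)=m$. It suffices to solve the system with right-hand sides $c_ic_ju_{ij}$. Given a solution of the equations with $i,j<m$, we append $f_m=0$ and $g_m=0$ and apply Theorem~\ref{ThmSystem} with $N=m$ and $\delta=2^{-m}/m$. This produces a solution of the equations with $i,j\le m$, and it moves each vector by less than $2^{-m}$. The limits as $m\to\infty$ solve all the equations.
\end{proof}

\subsection{Compact groups and the proof of Theorem \ref{ThmAbelian}}

The argument for compact groups is independent of the preceding ones. We will use Rosenthal's inequality \cite{Rosenthal}: if $2<t<\infty$ and $h_1,\dots,h_R\in L^t$ are independent random variables of mean zero, then
\begin{equation}\label{Rosenthal}
\Big\|\sum_rh_r\Big\|_t\le C_t\Big(\sum_r\|h_r\|_2^2\Big)^{1/2}+C_t\Big(\sum_r\|h_r\|_t^t\Big)^{1/t}.
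\end{equation}
Let $G$ be an infinite compact abelian group with normalized Haar measure and dual group $\widehat G$. Below, $C$ denotes constants that depend only on $p$.

\begin{lemma}\label{LemCompact}
For arbitrarily large $N$ there are pairwise disjoint sets $\Lambda_1,\dots,\Lambda_{N^2}\subseteq\widehat G$, each with $N$ elements, such that

(a) $\|\sum_{\gamma\in\Lambda_r}\gamma\|_p\le CN^{1/q}$ for each $r$, and

(b) $\|\sum_rh_r\|_q\le CN$, whenever $h_r\in\operatorname{span}\Lambda_r$ and $\|h_r\|_2\le1$ for all $r$.
\end{lemma}

\begin{proof}
Let $m\ge2$ be the least integer with $2m\ge q$. Functions $h_r$ as in (b) satisfy $|h_r|\le\sqrt N$. If they are independent with mean zero, then by \eqref{Rosenthal}
\begin{equation}\label{moment}
\Big\|\sum_rh_r\Big\|_{2m}\le C(N+N^{1/m}N^{1/2})\le2CN,
\end{equation}
which implies (b).

Suppose that the orders of the elements of $\widehat G$ are bounded. Then $\widehat G$ is a direct sum of finite cyclic groups, so for some prime $l$ it contains an infinite direct sum of copies of $\Z/l\Z$. Let $N+1$ be a power of $l$, choose $N^2$ subgroups of order $N+1$ whose sum is direct, and obtain the $\Lambda_r$ by removing the identity from each of them. Then the $h_r$ are independent with mean zero. Furthermore, $1+\sum_{\gamma\in\Lambda_r}\gamma$ equals $N+1$ on a set of measure $1/(N+1)$ and vanishes elsewhere. This gives (a).

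Otherwise let $N$ be arbitrary and $B=2mN+1$. Choose a character $\chi$ whose order is infinite or larger than $B^{N^2+1}$, and set
$$\chi_r=\chi^{B^r},\qquad\Lambda_r=\{\chi_r,\chi_r^2,\dots,\chi_r^N\}.$$
If $\prod_r\chi_r^{j_r}=1$ with $|j_r|\le mN$, then all $j_r$ are 0. Hence the sets $\Lambda_r$ are disjoint and have $N$ elements. It also follows that $\int|\sum_rh_r|^{2m}$ does not change when the $\chi_r$ are replaced by independent variables that are uniformly distributed on $\T$. Thus \eqref{moment} holds again.

Finally, $\chi_r$ is uniformly distributed either on $\T$ or on the $M$-th roots of unity for some $M>N$. For $|t|\le\pi$ we have $|\sum_{j=1}^Ne^{ijt}|\le\min(N,\pi/|t|)$, and this bound decreases with $|t|$. In both cases we obtain
$$\Big\|\sum_{\gamma\in\Lambda_r}\gamma\Big\|_p^p\le N^{p-1}+\frac1\pi\int_0^\pi\min(N,\pi/t)^p\,dt\le CN^{p-1},$$
which is (a).
\end{proof}

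\begin{proof}[Proof of Theorem \ref{ThmAbelian}]
On an abelian group $g\to\check g$ is an isometry of $L^q(G)$, so it makes no difference whether we use $\star$ or $*$. The noncompact case is Corollary~\ref{CorFactor} (a), and on a finite group convolution has an identity. Let $G$ be infinite and compact.

Take $N$ and $\Lambda_r$ as in Lemma~\ref{LemCompact}. By Khintchine's inequality there are signs such that $v_r=\sum_{\gamma\in\Lambda_r}\pm\gamma$ satisfies $\|v_r\|_q\le C\sqrt N$. Since $v_r=(\sum_{\gamma\in\Lambda_r}\gamma)*v_r$, the polynomial $v=\sum_rv_r$ satisfies
\begin{equation}\label{upper}
\|v\|_{A_p}\le CN^{5/2+1/q}.
\end{equation}

Suppose that $f\in L^p(G)$, $g\in L^q(G)$, and that $\hat f\hat g=\hat v$ on the spectrum of $v$. Let $\alpha_r$ and $\beta_r$ be the $\ell^2$-norms of the restrictions of $\hat f$ and $\hat g$ to $\Lambda_r$. Then $\alpha_r\beta_r\ge N$. By Lemma~\ref{LemCompact} (b) and duality $\sum_r\alpha_r\le CN\|f\|_p$, and by Bessel's inequality $\sum_r\beta_r\le N\|g\|_2\le N\|g\|_q$. Hence
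$$N^5\le\Big(\sum_r\sqrt{\alpha_r\beta_r}\Big)^2\le CN^2\|f\|_p\|g\|_q,$$
that is, $\|f\|_p\|g\|_q\ge N^3/C$.

Since $q>2$, the exponent in \eqref{upper} is less than 3. Thus, taking $N$ large and rescaling, we find for each $k\in\N$ a trigonometric polynomial $u_k$ with $\|u_k\|_{A_p}\le2^{-k}$ such that $\|f\|_p\|g\|_q\ge k$ whenever $\hat f\hat g=\hat u_k$ on the spectrum of $u_k$. Both properties persist if $u_k$ is multiplied by a character. As $\widehat G$ is infinite, we may therefore assume that the $u_k$ have disjoint spectra. Then $u=\sum_ku_k\in A_p(G)$, and $u=f*g$ would imply $\|f\|_p\|g\|_q\ge k$ for every $k$.
\end{proof}

\section{Shift invariant subspaces}\label{sec:shift}

In this section $G=\Z$ and $1<p<2$.

\subsection{The proofs of Theorems \ref{ThmIndex} and \ref{ThmUniversal}}

Corollary~\ref{CorFactor} (b) and a solution of \eqref{biorth} differ only in that the latter must be analytic. We construct an analytic solution that also satisfies two norm estimates.

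\begin{lemma}\label{LemBasis}
There are $f_i\in\ell^p_A\cap A(\D)$ and $g_j\in\ell^q(\Z)$, $i,j\in\N$, with $f_i\star g_j=\delta_{ij}$ and such that for all $c\in\ell^p(\N)$ and $h\in\ell^p(\Z)$
\begin{equation}\label{basis}
\Big\|\sum_ic_if_i\Big\|_p\le2\|c\|_p,\qquad\Big(\sum_j|\la h,g_j\ra|^p\Big)^{1/p}\le2\|h\|_p .
\end{equation}
\end{lemma}

\begin{proof}
Let $m\ge1$, and suppose that we have a solution of the equations with $i,j<m$ in which the first factors belong to $\ell^p_A\cap A(\D)$. Let $X$ and $Y$ be the sets of its first and second factors, and put $\delta=2^{-m}m^{-2}$. Apply Lemma~\ref{LemOneTerm} with $v=w=1$ and $\eps=\delta^2$. We obtain finitely supported unit vectors $x_m\in\ell^p_A$ and $y_m\in\ell^q(\Z)$, and we may require that they vanish on the supports of the vectors $x_i,y_i$, $i<m$, from the earlier steps.

After $x_m$ and $y_m$ have been appended, the equations with $i,j\le m$ hold up to errors of norm less than $\delta^2$. Theorem~\ref{ThmSystem} yields an exact solution. It moves each of the $2m$ vectors by less than $2^{-m}/m$, and for the first factors this is also true in the norm of $A(\D)$.

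Hence as $m\to\infty$ the vectors converge to a solution $f_i\in\ell^p_A\cap A(\D)$, $g_j\in\ell^q(\Z)$ of all the equations, and
$$\sum_i\|f_i-x_i\|_p\le1,\qquad\sum_j\|g_j-y_j\|_q\le1.$$
Because of the disjoint supports, the inequalities \eqref{basis} hold with constant 1 for $x_i$ and $y_j$ in place of $f_i$ and $g_j$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmIndex}]
Apply Lemma~\ref{LemIndex} to the first $N$ pairs from Lemma~\ref{LemBasis}, and then to all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUniversal}]
Let $f_i$ and $g_j$ be as in Lemma~\ref{LemBasis}, and let $\HM=[f_1,f_2,\dots]$. For $h\in\ell^p(\Z)$ put $\Phi h=(\la h,g_j\ra)_{j\in\N}$. By \eqref{basis}, $\Phi$ is a bounded operator into $\ell^p(\N)$. Since $\sum_n\|T^n\|<\infty$, the formula
$$\Theta h=\sum_{n=0}^\infty T^n\Phi(z^{-n}h)$$
defines a bounded operator $\Theta:\HM\to\ell^p(\N)$.

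Let $e_i$ be the standard unit vectors of $\ell^p(\N)$. For $l\in\Z$ we have $\Phi(z^lf_i)=\delta_{l0}e_i$, and hence $\Theta(z^lf_i)=T^le_i$ for $l\ge0$. It follows that $\Theta(zh)=T\Theta h$ for all $h\in\HM$, so $\HN=\ker\Theta$ is invariant. Furthermore, $\Theta$ is onto, because $\Theta(\sum_ic_if_i)=c$ for each $c\in\ell^p(\N)$. Thus $\Theta$ induces an isomorphism of $\HM/\HN$ onto $\ell^p(\N)$ that intertwines the shift with $T$.
\end{proof}

\subsection{Subspaces without multipliers}

\begin{proof}[Proof of Theorem \ref{ThmNoMult}]
Let $\delta_m=2^{-m-1}/m$ and $c_m=\delta_m^2/2$. We will find $h_i\in\ell^p_A\cap A(\D)$ and $g_j\in\ell^q(\Z)$ such that
\begin{equation}\label{triangular}
h_1\star g_m=c_m\ \text{ for } m\ge1,\qquad h_i\star g_m=0\ \text{ for }2\le i\le m .
\end{equation}

At the $m$-th step we append $h_m=1$ and $g_m=0$ to the vectors from the previous step. For $i,j\le m$ let $u_{ij}$ be the current value of $h_i\star g_j$, with the single exception that $u_{1m}=c_m$ instead of 0. Since $\|1\|_{A_p}=1$, Theorem~\ref{ThmSystem} applies with $N=m$ and $\delta=\delta_m$. The resulting vectors satisfy the equations in \eqref{triangular} that involve $g_1,\dots,g_m$. Each vector has moved by less than $2^{-m-1}$, and for the $h_i$ this is also true in the norm of $A(\D)$.

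The limits therefore exist and satisfy \eqref{triangular}, and
$$\|h_i-1\|_p\le2^{-i},\qquad\|h_i-1\|_\T\le2^{-i}.$$
In particular, no $h_i$ is zero, and $|h_1|\ge1/2$ on $\T$. By \eqref{triangular} we have $[h_2,\dots,h_m]_\Z\subseteq\HK_{g_m}$. The theorem now follows from Lemma~\ref{LemKernel} with $f=h_1$ and $g=g_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorExhaust}]
(a) Suppose that $\psi h_2=\varphi$ for multipliers $\varphi$ and $\psi$. Then $\varphi\in[h_2]_\Z$ by \eqref{multInv}, so $\varphi=0$. Since $h_2\ne0$ a.e.\ on $\T$, this forces $\psi=0$.

(b) For $\Gamma=\Z$ take $F=[h_1]_\Z$ and $E_m=[h_2,\dots,h_{m+1}]_\Z$. The closure of $\bigcup_mE_m$ is translation invariant and contains $1=\lim_ih_i$, so it is all of $\ell^p(\Z)$.

In general let $\eta\in\Gamma$ have infinite order. To a translation invariant subspace $E\subseteq\ell^p(\Z)$ associate the left invariant subspace
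$$\widetilde E=\{f\in\ell^p(\Gamma):(f(\xi\eta^n))_{n\in\Z}\in E\text{ for all }\xi\in\Gamma\}.$$
A choice of representatives for the left cosets of $\{\eta^n:n\in\Z\}$ identifies $\ell^p(\Gamma)$ with an $\ell^p$-sum of copies of $\ell^p(\Z)$, and $\widetilde E$ with the corresponding sum of copies of $E$. Hence $\widetilde F$ and $\widetilde E_m$ have the required properties.
\end{proof}

\section{Further questions}\label{sec:questions}

Our construction moves each correction far out along the integers, and it is essential that this costs nothing. Consider instead the norm
$$\|f\|^p=\sum_{n=0}^\infty(n+1)^{\beta p}|\hat f(n)|^p .$$
For $\beta>1/q$ the resulting space is a Banach algebra, and the index is always 1 by \cite{Richter}. Theorem~\ref{ThmIndex} is the case $\beta=0$.

\begin{ques}
If $1<p<2$ and $0<\beta\le1/q$, then does every nonzero invariant subspace of this space have index 1?
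\end{ques}

The functions in Theorem~\ref{ThmIndex} come from a limiting process. In the Bergman space one can obtain large index from spans of subspaces that are defined by zero sets, see \cite{Hedenmalm,HRS}.

\begin{ques}
Let $1<p<2$. Can two zero-based invariant subspaces of $\ell^p_A$ span a subspace of index 2?
\end{ques}

Finally, the factorials in the norm of $\HF_p$ arise because the variables $z_\nu$ commute. That is the reason for the abelian subgroup in Theorem~\ref{ThmSystem}, and it leaves out, for example, infinite discrete groups all of whose abelian subgroups are finite.

\begin{ques}
Does Corollary~\ref{CorFactor} hold for every noncompact locally compact group?
\end{ques}

\end{document}
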